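\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Fl}{\mathrm{Fl}}
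\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{A Schanuel theorem for $p$-adic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp bound for the number of analytic relations over a $p$-adic field among the values of an arbitrary finite set of crystalline periods. No hypothesis is made on fields of definition. For example, if $\varphi^hf=pf$ and $f\neq0$, then at least $h-1$ of the $h$ numbers $\theta(\varphi^jf)\in\mathbb{C}_p$ are algebraically independent over $\Qp$. On the infinite level moduli spaces of admissible pairs for reductive groups, it follows that every non-transverse intersection of the Hodge and Hodge--Tate period maps with an analytic subvariety over a $p$-adic field comes from a polynomial identity among crystalline periods. An example in height three shows that these identities need not be of group-theoretic origin, contrary to the Ax--Schanuel conjecture of Howe and Klevdal. The bounds are deduced from a vanishing theorem for differential forms on the Fargues--Fontaine curve.
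\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C/\Qp$ be a complete algebraically closed extension and let $L\subseteq C$ be a $p$-adic field containing $\Qb$. In \cite{How,HK1,HK2}, Howe and Howe--Klevdal showed that the periods of $p$-divisible groups over $\mc O_C$, and more generally of admissible pairs, obey analogs of Schneider's theorem and of the Ax--Lindemann theorem, with $\overline L$ in place of $\overline{\QQ}$. Each of these results begins with an object or a family defined over $\overline L$ and draws transcendence from its Galois representation.

The conjectures of Schanuel and Andr\'e in classical transcendence theory ask for more. They allow the moduli as well as the periods to be transcendental, and they bound the number of relations between the two. In \cite[Conjecture 6.4.1]{HK3}, Howe and Klevdal proposed a $p$-adic statement of this strength for basic local Shimura varieties. The difficulty is that a general $C$-point carries no representation of the Galois group of a $p$-adic field.

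The purpose of this paper is to prove a theorem of Schanuel type for all crystalline periods, with no hypothesis on fields of definition. It says that every unexpected analytic relation among the values of periods in $C$ is forced by polynomial identities among the periods themselves. We first state the general result, then its consequences for local Shimura varieties, and then the vanishing theorem behind both.

\subsection{The Schanuel inequality}
Let $X$ be the Fargues--Fontaine curve of $C$, with its point $\infty$ and its period rings $B\subseteq B^+_{\dR}$. Let $\theta\colon B^+_{\dR}\to C$ be Fontaine's map and let $t\in B^{\varphi=p}$ generate its kernel. An isocrystal $W$ over $\Qb$ defines a vector bundle $\mc E(W)$ on $X$. We call a section
\[ x\in H^0(X,\mc E(W))=(W\otimes_{\Qb}B)^{\varphi=1} \]
a \emph{period vector}, and its coordinates \emph{crystalline periods}. The comparison matrix of any admissible pair over $C$ becomes a period vector after multiplication by a power of $t$. For a $p$-divisible group the comparison matrix $x$ is itself a period vector, and $\theta(x)$ is the matrix of the Hodge--Tate map \cite[\S5]{SW}.

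Let $Y_x$ be the smallest $\Qb$-subvariety of the affine space $W$ containing $x$, so that $\dim Y_x=\trdeg_{\Qb}x$. The tangent space of $Y_x$ at $x$ is stable under Frobenius and defines a subbundle $\mc T_x\subseteq\mc E(W)$ of rank $\dim Y_x$. If $S\subseteq W_L$ is a locally closed analytic subvariety, we say that $x$ \emph{lies on $S$ modulo $t^m$} if $\theta(x)\in S(C)$ and $f(x)\in t^mB^+_{\dR}$ for every local equation $f$ of $S$. In that case we write $\mc T_{x,S,m}\subseteq\mc T_x$ for the subsheaf of sections $v$ with $df_x(v)\in t^mB^+_{\dR}$ for all these $f$.

\begin{maintheorem}\label{main.schanuel}
Let $x\in H^0(X,\mc E(W))$, let $m\geq1$, and let $S\subseteq W_L$ be a smooth equidimensional locally closed analytic subvariety. If $x$ lies on $S$ modulo $t^m$, then $\mc T_{x,S,m}$ has non-negative Harder--Narasimhan slopes. Consequently, for $\lambda$ the largest slope of $\mc E(W)$,
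\[ \dim S\ \geq\ \dim Y_x-\frac{\deg\mc T_x}{m}\ \geq\ \Bigl(1-\frac{\lambda}{m}\Bigr)\dim Y_x. \]
In particular,
\[ \trdeg_L\theta(x)\ \geq\ \trdeg_{\Qb}x-\deg\mc T_x. \]
\end{maintheorem}

The integer $\deg\mc T_x$ is the dimension of the Banach--Colmez space of first order deformations of $x$ inside $Y_x$. The theorem therefore says that $\theta(x)$ never satisfies more new relations than there are parameters with which to impose them. Here are two explicit consequences.

\begin{maincorollary}\label{main.explicit}
Let $h\geq2$.
\begin{enumerate}
\item If $0\neq f\in B^{\varphi^h=p}$, then at least $h-1$ of the numbers $\theta(\varphi^jf)$, $0\leq j<h$, are algebraically independent over $L$. Equivalently, for any $u\in C$ with $0<|u|<1$ and any compatible system of $p$-power roots of $u$, this holds for the numbers
\[ \sum_{n\in\mathbb Z}p^{-n}u^{p^{hn+j}},\qquad 0\leq j<h. \]
\item If $f_1,\dots,f_n\in B^{\varphi^h=p}$ are linearly independent over $\QQ_{p^h}$, then the numbers $\theta(\varphi^jf_i)$ generate a field of transcendence degree at least $\frac14\log_2(n/2)$ over $L$.
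\end{enumerate}
The bound in \textup{(1)} is attained. For every $n$ there are $f_i$ as in \textup{(2)} for which the transcendence degree is at most $h(2+\log_2n)$.
\end{maincorollary}

\subsection{Local Shimura varieties}
Let $G/\Qp$ be a connected reductive group and let $\mc M=\mc M_{b,[\mu]}$ be an infinite level moduli space of $G$-admissible pairs \cite{HK2}. We do not assume that $b$ is basic or that $[\mu]$ is minuscule. We assume that $L$ contains the reflex field, and we write
\[ \pi=(\pi_{\Hdg},\pi_{\HT})\colon\mc M\to\mathrm D=\Fl_{[\mu^{-1}]}\times\Fl_{[\mu]} \]
for the period map. A point $z\in\mc M(C)$ is given by its crystalline period $g\in G(B[1/t])$, and we let $Y_g\subseteq G_{\Qb}$ be the Zariski closure of $g$. As in \cite[\S6.2]{HK3}, the tangent space of $\mc M$ at $z$ is the space of sections of a bundle $\mc E_{\max}$ on $X$, and a smooth subvariety $S$ through $\pi(z)$ defines a modification $\mc E_S\subseteq\mc E_{\max}$. The intersection of $\mc M$ with $S$ is transverse at $z$ exactly when $\mc E_S$ has non-negative slopes. The tangent space of $Y_g$ defines a subbundle $\mc T_g\subseteq\mc E_{\max}$. We recall these constructions in \S\ref{ss.shimura}.

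\begin{maintheorem}\label{main.shimura}
Let $z\in\mc M(C)$ have crystalline period $g$, and let $S\subseteq\mathrm D_L$ be a smooth locally closed analytic subvariety containing $\pi(z)$. Then $\mc T_g\cap\mc E_S$ has non-negative slopes. In particular, if $Y_g$ dominates the adjoint group of $G$, then $\mc M$ intersects $S$ transversely at $z$. For minuscule $[\mu]$, this forces $\dim S\geq\dim\Fl_{[\mu]}$.
\end{maintheorem}

Thus every non-transverse intersection lies in a locus $\{g\in Y\}$, for $Y\subsetneq G_{\Qb}$ a Frobenius-stable algebraic subvariety. Special subvarieties arise when $Y$ is a coset of a subgroup. The conjecture of \cite{HK3} predicts that special subvarieties suffice to explain exceptional intersections. They do not, and in fact no lower bound for the transcendence degree can grow with the motivic Galois group.

\begin{maintheorem}\label{main.example}
There are infinitely many pairwise non-isogenous one-dimensional formal groups of height $3$ over $\mc O_{\mathbb C_p}$, each with endomorphism ring $\mathbb Z_p$, whose Hodge and Hodge--Tate filtrations are all defined over a single field of transcendence degree at most one over $\Qb$. In particular, \cite[Conjecture 6.4.1]{HK3} fails for the Lubin--Tate space of height $3$.
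\end{maintheorem}

\begin{remark}
As in \cite{HK1}, transcendence in this paper is over $p$-adic fields, and we say nothing about the $p$-adic Schanuel conjecture over $\QQ$. We also do not address the stronger condition of connected transversality in \cite[\S6.2]{HK3}.
\end{remark}

\subsection{Differential forms on the curve}
A tuple of crystalline periods $a$ gives rational differential forms $\sum c_i\,da_i$ on $X$. We call such a form \emph{regular} if, at every classical point, it takes integral values on the derivations of $B^+_{\dR}$ that satisfy the chain rule for convergent power series (Definition \ref{def.regular}). Theorems \ref{main.schanuel} and \ref{main.shimura} follow quickly from the next result.

\begin{maintheorem}\label{main.vanishing}
Every regular differential form is zero.
\end{maintheorem}

To prove it, we move a tuple of periods $x$ by the automorphisms of a large perfectoid field. These automorphisms need not fix $\infty$, and they replace the missing Galois action. The orbit of $x$ has no evident smoothness, so we enlarge it to its closure for a class of analytic maps between Banach spaces that we call \emph{tame}. This closure is a Banach manifold whose tangent spaces are Banach--Colmez spaces. The identity components of the tangent spaces form a foliation of finite codimension, and a slope inequality shows that its leaves sweep out algebraic varieties. A regular form vanishes along the leaves. Since the orbit has more points than there are leaves, the form descends to a smaller perfectoid field, and we conclude by a maximality argument.

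\subsection{Related work}
For objects defined over $\overline L$, the transcendence of Hodge--Tate periods goes back to Serre \cite{Ser}, building on work of Sen. The case of Theorem \ref{main.shimura} in which $S$ is a point recovers the characterization of special points in \cite[Corollary C]{HK1} for reductive $G$ and minuscule $[\mu]$ (Example \ref{ex.special}). Theorem \ref{main.schanuel} has the shape of the specialization theorems of Siegel--Shidlovsky, Nishioka \cite{Nis}, and Anderson--Brownawell--Papanikolas \cite{ABP}, although its proof is unrelated to theirs.

Several ideas in the proof come from elsewhere. The use of differentials to prove statements of Schanuel type is due to Ax \cite{Ax}. Theorem \ref{main.vanishing} is modeled on the freeness of the general member of a dominating family of rational curves \cite[II.3]{Kol}. Tangent spaces of Banach--Colmez type appear in \cite{FS,IW,HK3}. Howe and Li \cite{HL} applied the implicit function theorem for Banach manifolds to describe intersections that are assumed to be transverse, whereas our task is to prove transversality. The algebraicity of the leaves adapts the method of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bost}.

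\subsection{Outline}
In \S\ref{s.prelim} we collect facts about the curve. In \S\ref{s.derivations} we construct analytic derivations and define regular forms. In \S\ref{s.tame} we introduce tame maps, and in \S\ref{s.orbit} we use them to study the orbit of a tuple of periods. We prove Theorem \ref{main.vanishing} in \S\ref{s.vanishing} and the remaining results in \S\ref{s.applications}.

\section{Preliminaries}\label{s.prelim}

This section sets up notation and records what we need about the curve and the sections of its vector bundles.

\subsection{Notation}
A $p$-adic field is a complete discretely valued extension of $\Qp$ with perfect residue field. Enlarging $L$ only strengthens our results, so we assume that its residue field $k$ is algebraically closed. We put $L_0=W(k)[1/p]$, a subfield of finite index in $L$, and we embed $k$ in $C^\flat$ by Teichm\"uller representatives.

Analytic spaces over $L$ and $L_0$ are taken in the sense of Berkovich \cite{Ber}. At points with coordinates in the completion of $\overline L$, germs of subvarieties in this sense are the same as rigid analytic germs.

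\subsection{The curve}\label{ss.curve}
Fix $h\geq1$ and put $E=\QQ_{p^h}$. Let $F\supseteq k$ be an algebraically closed perfectoid field of characteristic $p$. Let $\mc Y_F$ be the locus $p[\varpi]\neq0$ in $\mathrm{Spa}\,W(\mc O_F)$, for $\varpi$ a pseudo-uniformizer, and let $B_F=\mc O(\mc Y_F)$. We write
\[ P_d(F)=B_F^{\varphi^h=p^d},\qquad P(F)=\bigoplus_{d\geq0}P_d(F),\qquad\mc K(F)=\Frac P(F), \]
and $X_h=\mathrm{Proj}\,P(F)$. For $F=C^\flat$ we have $X_h=X\otimes_{\Qp}E$. We also put $P(k)=\mc K(k)=E$. A \emph{homogeneous fraction} is a quotient of homogeneous elements of $P(F)$. Those of degree $d$ are the rational sections of $\mc O(d)$. We use the following facts from \cite{FF} and \cite[Chapter II]{FS}.

\begin{enumerate}
\item $P_0(F)=E$, and $\ell(u)=\sum_{n\in\mathbb Z}p^{-n}[u^{p^{hn}}]$ defines a homeomorphism from the maximal ideal $\mf m_F$ onto the $E$-Banach space $P_1(F)$.
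\item A non-zero element of $P_d(F)$, $d\geq1$, is a product of $d$ elements of $P_1(F)$. These are unique up to order and scaling by $E^\times$.
\item For each classical point $y\in\mc Y_F$ there is a $t_y\in P_1(F)$ whose zeros are simple and form the $\varphi^h$-orbit of $y$. Every non-zero element of $P_1(F)$ arises in this way, and these orbits are the closed points of $X_h$. The completed local ring $B^+_{\dR,y}$ is a discrete valuation ring with uniformizer $t_y$ and residue map $\theta_y$ onto a complete algebraically closed field $C_y$. The map $P_m(F)\to B^+_{\dR,y}/t_y^m$ is surjective.
\item The ring of functions on a connected affinoid open of $\mc Y_F$ is a principal ideal domain whose maximal ideals are the classical points.
\item Every vector bundle on $X_h$ is a sum of stable bundles $\mc O(\lambda)$. The space $H^0(\mc O(\lambda))$ is zero for $\lambda<0$ and infinite dimensional for $\lambda>0$. The space $H^1(\mc O(\lambda))$ is zero for $\lambda\geq0$ and infinite dimensional for $\lambda<0$. A bundle with non-negative slopes is generated by its global sections.
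\end{enumerate}
The map $L_0\otimes_EP(F)\to B_F$ is injective, as one sees by applying $\varphi^h$ to a shortest linear relation among homogeneous elements. Hence the algebraic relations among elements of $P(F)$ over $\Qb$ or $L_0$ are generated by those over $E$.

\subsection{Banach--Colmez subspaces}
The cohomology groups of coherent sheaves on $X_h$ are $E$-Banach spaces, and the maps in long exact sequences are continuous \cite{Col,LB}. Let $\mc V$ be a vector bundle. A \emph{BC subspace} of $H^0(\mc V)$ is the image of $H^0(\mc F)$ under a map of vector bundles $\mc F\to\mc V$. It is \emph{connected} if $\mc F$ can be chosen with positive slopes.

\begin{lemma}\label{lem.bc}\hfill
\begin{enumerate}
\item BC subspaces are closed. They are stable under finite sums and intersections, and under images and preimages by maps of vector bundles.
\item BC subspaces satisfy the descending chain condition. In particular, any intersection of BC subspaces is a finite subintersection.
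\item A BC subspace $T$ contains a unique connected BC subspace $T^\circ$ of finite codimension, and $T^\circ$ contains every connected BC subspace of $T$. There is a map $\mc G\to\mc V$, where $\mc G$ has positive slopes, inducing $H^0(\mc G)\cong T^\circ$. A map of bundles carrying $T_1$ onto $T_2$ carries $T_1^\circ$ onto $T_2^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Intersections and preimages are given by fiber products of bundles. Let $\mc F\to\mc V$ have kernel $\mc N$ and cokernel $\mc Q$. The image $T$ of $H^0(\mc F)$ is cut out by a continuous map to $H^0(\mc Q)$ followed, on its kernel, by a continuous map to $H^1(\mc N)$. This gives (1).

Replace $\mc F$ by its part of non-negative slope, and then divide by the part of non-negative slope of the kernel. We may thus assume that $\mc F$ has non-negative slopes and $\mc N$ has negative slopes, so that $H^0(\mc F)\cong T$. Suppose that $\mc V$ has non-negative slopes and that $T\neq H^0(\mc V)$. Then $H^0(\mc V)/T$ is an extension of $H^0(\mc Q)$ by $H^1(\mc N)$, and
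\[ \deg\mc V-\deg\mc F=\deg\mc Q-\deg\mc N. \]
Either this number is positive and $T$ has infinite codimension, or $\mc N=0$ and $\mc Q$ is a non-zero trivial bundle. In both cases $(\deg\mc F,\rk\mc F)<(\deg\mc V,\rk\mc V)$ lexicographically, which gives (2). The second case cannot occur if $\mc V$ has positive slopes. So a connected BC subspace has no proper BC subspace of finite codimension, and (3) follows on taking for $\mc G$ the part of $\mc F$ of positive slope.
\end{proof}

\subsection{A slope inequality}

\begin{lemma}\label{lem.slope}
Let $a\geq0$ and $\epsilon>0$. Let $\mc F$ be a bundle of rank $r$ with all slopes at least $\epsilon$, and let $\mc Q$ be a bundle with $\deg\mc Q\geq-a\rk\mc Q$. Suppose that $\mc Q$ has a finite filtration by subbundles with injections $\gr^j\mc Q\hookrightarrow\Sym^j\mc F^\vee$, $j\geq0$. Then
\[ \rk\mc Q\leq2\binom{r+\lfloor2a/\epsilon\rfloor}{r}. \]
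\end{lemma}

\begin{proof}
Put $r_j=\rk\gr^j\mc Q$. Then $\deg\gr^j\mc Q\leq-\epsilon jr_j$, so $\sum jr_j\leq(a/\epsilon)\rk\mc Q$. The indices $j\leq2a/\epsilon$ therefore account for at least half of the rank, and $r_j\leq\rk\Sym^j\mc F^\vee$.
\end{proof}

\section{Analytic derivations}\label{s.derivations}

In this section we construct derivations of $B^+_{\dR}$ that respect convergent power series, and we use them to define regular forms. Fix a classical point $y\in\mc Y_{C^\flat}$ and write $\mc B=B^+_{\dR,y}$.

\subsection{Analytic independence}
A tuple $c\in C_y^n$ defines a point of the analytic affine space over $L_0$. Let $\mc O_c$ be its local ring, which is Noetherian, and let $\mf m_c$ be the maximal ideal. We say that $c$ is \emph{analytically independent} if $\mf m_c=0$, in which case evaluation at $c$ identifies $\mc O_c$ with a subfield of $C_y$. An infinite family is analytically independent if its finite subfamilies are.

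\begin{lemma}\label{lem.dependence}
Let $c\in C_y^n$ be analytically independent.
\begin{enumerate}
\item If $c'_1,\dots,c'_m\in C_y$ are algebraic over $\mc O_c$, then $\mf m_{(c,c')}$ is generated by their minimal polynomials.
\item If $c'\in C_y$ and $(c,c')$ is not analytically independent, then $c'$ is algebraic over $\mc O_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following fact \cite[\S\S3.1--3.3]{Ber}. If $m$ functions vanishing at a point of $\mathbb A^{n+m}$ have invertible Jacobian there with respect to the last $m$ variables, then their zero locus is \'etale over $\mathbb A^n$ at that point, so that the map of local rings is finite \'etale. Over $c$, the local ring of the zero locus is thus a finite field extension of $\mc O_c$. This proves (1).

For (2), let $f\neq0$ be a function on a connected open neighborhood $O$ of $(c,c')$ with $f(c,c')=0$. The fiber of $O$ over $c$, viewed in the analytic line over $C_y$, is the preimage of an open subset of the line over the completion of $\overline{L_0(c)}$. It therefore contains a connected neighborhood $\Delta$ of $c'$ that is an open disc minus finitely many closed discs, all defined over $\overline{L_0(c)}$. Choose $c''\in\overline{L_0(c)}$ in $\Delta$. By (1), the non-zero germ of $f$ at $(c,c'')$ is a unit times a power of the minimal polynomial of $c''$. Hence $f(c,\cdot)$ is not identically zero on $\Delta$, and it has a zero of finite order at $c'$. After differentiating $f$ in the last variable we may assume that this zero is simple, and then the fact above applies.
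\end{proof}

\subsection{Derivations}
For $a\in\mc B^n$ and $f\in\mc O_{\theta_y(a)}$ there is a well-defined element $f(a)\in\mc B$. Indeed, an element of the Banach algebra $\mc B/t_y^m$ is invertible, or power-bounded, as soon as its image in $C_y$ is, so the universal property of a rational neighborhood of $\theta_y(a)$ applies. Taylor's formula computes $f(a+e)$ for $e\in t_y\mc B^n$.

\begin{definition}
A derivation $\delta\colon\mc B\to\mc B$ is \emph{analytic} if
\[ \delta(f(a))=\sum_i\partial_if(a)\,\delta(a_i) \]
for all $n$, all $a\in\mc B^n$, and all $f\in\mc O_{\theta_y(a)}$. It is \emph{logarithmic} if, in addition, $\delta(t_y)\in t_y\mc B$.
\end{definition}

The analytic derivations form a $\mc B$-module. They kill $L_0$, and hence any finite extension $L'$ of $L_0$ in $\mc B$. They also satisfy the chain rule for germs with coefficients in $L'$, since these form a direct factor of $\mc O_{\theta_y(a)}\otimes_{L_0}L'$.

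\begin{lemma}\label{lem.derivations}
Let $(b_j)$ be a family in $\mc B$ whose image in $C_y$ is analytically independent. There are analytic derivations $D_t$ and $D_j$ with
\[ D_t(t_y)=1,\qquad D_t(b_j)=0,\qquad D_j(t_y)=0,\qquad D_j(b_i)=\delta_{ij}. \]
\end{lemma}

\begin{proof}
We may assume that the family is maximal. Let $\mc O_{\mathbf b}\subseteq C_y$ be the union of the fields $\mc O_{\theta_y(b)}$ over finite subfamilies $b$. By Lemma \ref{lem.dependence}(2), $C_y$ is algebraic over $\mc O_{\mathbf b}$. The map $f\mapsto f(b)$ embeds $\mc O_{\mathbf b}$ in $\mc B$, and by Hensel's lemma it extends to a ring section $s\colon C_y\to\mc B$. The partial derivatives on $\mc O_{\mathbf b}$ extend to derivations $D_j$ of $C_y$.

We claim that, for every tuple $c$ in $C_y$ and every $f\in\mf m_c$,
\[ f(s(c))=0\qquad\text{and}\qquad\sum_i\partial_if(c)D_j(c_i)=0. \]
We may add finitely many $\theta_y(b_j)$ to $c$ so that the other entries are algebraic over their local ring. The $f\in\mf m_c$ satisfying these equations form an ideal, which contains the minimal polynomials by construction. The claim thus follows from Lemma \ref{lem.dependence}(1). Applying it to the tuple $(c,f(c))$ for an arbitrary $f\in\mc O_c$, we find that $f(s(c))=s(f(c))$ and that $D_j$ satisfies the chain rule on $C_y$.

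Now use $s$ to identify $\mc B$ with $C_y[[t_y]]$. Let $D_j$ act on coefficients and let $D_t=d/dt_y$. If $a=c+e$, with $c$ constant and $e\in t_y\mc B^n$, then $f(a)=\sum_\alpha\partial^\alpha f(c)e^\alpha/\alpha!$. Differentiating term by term shows that these derivations are analytic.
\end{proof}

\subsection{Regular forms}

\begin{definition}\label{def.regular}
A \emph{differential form} on $X_h$ is an element
\[ \omega=\sum_ic_i\,da_i\in\Omega_{\mc K(C^\flat)/E}, \]
where the $a_i\in P(C^\flat)$ are homogeneous and $c_i$ is a homogeneous fraction of degree $-\deg a_i$. It is \emph{regular} if
\[ \omega(\delta):=\sum_ic_i\,\delta(a_i)\in B^+_{\dR,y} \]
for every classical point $y\in\mc Y_{C^\flat}$ and every analytic derivation $\delta$ of $B^+_{\dR,y}$.
\end{definition}

Theorem \ref{main.vanishing} refers to this definition, for arbitrary $h$.

\section{Tame maps}\label{s.tame}

In this section we define a class of analytic maps that retains the finiteness properties of BC subspaces and is stable under the implicit function theorem. We work on $X_h$ over any $F$ as in \S\ref{ss.curve}, and we write $V=H^0(\mc V)$ and $V'=H^0(\mc V')$ for vector bundles $\mc V$ and $\mc V'$.

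We use the theory of analytic manifolds modeled on $E$-Banach spaces, including the implicit function theorem \cite[5.6.7]{Bou}; see also \cite[\S3]{HL}. Since $E$ is discretely valued, every closed subspace of an $E$-Banach space has a closed complement \cite[Proposition 10.5]{Sch}.

\subsection{Definitions and first properties}
A continuous linear map from $V$ to a Banach space $M$ is \emph{tame} if its kernel is a BC subspace and its image is closed. For example, a map induced by a morphism from $\mc V$ to a coherent sheaf is tame, by the proof of Lemma \ref{lem.bc}(1).

\begin{lemma}\label{lem.linear}\hfill
\begin{enumerate}
\item If $\alpha\colon V\to M$ is tame and $\beta\colon V'\to V$ is induced by a map of bundles, then $\alpha\beta$ is tame.
\item Let $\alpha\colon V\to M$ be continuous, and let $q_j\colon M\to M_j$ be a jointly injective family of continuous linear maps. If every $q_j\alpha$ is tame, then so is $\alpha$.
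\item If $\alpha\colon V\oplus V'\to M$ is tame, then so is the induced map $V\to M/\alpha(V')$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the subspace $\beta(V')+\ker\alpha$ is BC, hence closed, and $V/\ker\alpha\to M$ is a closed embedding. The statement on kernels is part of Lemma \ref{lem.bc}(1).

In (2), finitely many indices $j$ suffice to cut out $\ker\alpha$, by Lemma \ref{lem.bc}(2). The corresponding map $V\to\prod M_j$ is tame, by (1) applied to the diagonal. So this map is bounded below on $V/\ker\alpha$, and hence so is $\alpha$.

In (3), $\alpha(V')$ is closed by (1). The induced map has closed image, and its kernel is the projection of $\ker\alpha$.
\end{proof}

A \emph{test algebra} is a finite dimensional local $E$-algebra $A$ with residue field $E$. An \emph{$A$-point} of an open set $U\subseteq V$ is an element of $V\otimes_EA$ whose reduction lies in $U$. An analytic map $\phi\colon U\to M$ can be evaluated at an $A$-point $\xi$ by Taylor's formula, and it has a derivative $d\phi_\xi\colon V\otimes A\to M\otimes A$. We identify $V\otimes A$ with $H^0(\mc V\otimes_EA)$.

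\begin{definition}
An analytic map $\phi\colon U\to M$ is \emph{tame} if $d\phi_\xi$ is tame for every test algebra $A$ and every $A$-point $\xi$ with $\phi(\xi)=0$.
\end{definition}

\begin{lemma}\label{lem.tame}\hfill
\begin{enumerate}
\item A polynomial map induced by a morphism $\bigoplus_{j\leq m}\Sym^j\mc V\to\mc V'$ is tame.
\item Parts \textup{(1)} and \textup{(2)} of Lemma \ref{lem.linear} hold with $\alpha$ replaced by an analytic map. In particular, a pair of tame maps is tame.
\item If $\phi$ is tame, then so is $(z,v)\mapsto(\phi(z),d\phi_z(v))$ on $U\times V$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) every derivative is induced by a map of bundles, and (2) follows from Lemma \ref{lem.linear}. For (3), a zero $(\xi,\eta)$ over $A$ is the same as a zero $\xi+\varepsilon\eta$ of $\phi$ over $A[\varepsilon]/\varepsilon^2$, and the two derivatives agree.
\end{proof}

\subsection{Elimination of variables}\label{ss.elimination}
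Let $\Phi$ be a tame map from a neighborhood of $(x,0)\in V\oplus V'$ to $M$, with $\Phi(x,0)=0$. Let $K$ and $M'$ be the kernel and image of the partial derivative $\partial_2\Phi_{(x,0)}$, and choose closed complements
\[ V'=K\oplus V'',\qquad M=M'\oplus M''. \]
For $z$ near $x$ and $u$ in a small ball $K_0\subseteq K$, the implicit function theorem gives a unique small $\psi(z,u)\in u+V''$ with $\Phi(z,\psi(z,u))\in M''$. After shrinking, we obtain an analytic map
\[ \widetilde\Phi(z)=\bigl(\Phi(z,\psi(z,u))\bigr)_{u\in K_0} \]
with values in the Banach space of bounded functions $K_0\to M''$.

\begin{lemma}\label{lem.elimination}
The map $\widetilde\Phi$ is tame near $x$.
\end{lemma}

\begin{proof}
Shrink so that $\partial_2\Phi$ maps $V''$ isomorphically onto a complement of $M''$ at every point. The same then holds at $A$-points, after tensoring with $A$. Suppose $\widetilde\Phi(\xi)=0$ and fix $u\in K_0$. Differentiating the identity $\Phi(\xi,\psi(\xi,u))=0$ in $u$ shows that, at $(\xi,\psi(\xi,u))$, the map $\partial_2\Phi$ vanishes on a complement of $V''\otimes A$. Its image is therefore a complement of $M''\otimes A$. By the chain rule, the $u$-component of $d\widetilde\Phi_\xi$ is the map
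\[ V\otimes A\longrightarrow(M\otimes A)/\operatorname{im}\partial_2\Phi\cong M''\otimes A \]
induced by $d\Phi$. It is tame by Lemma \ref{lem.linear}(3). Since this holds for all $u$, Lemma \ref{lem.linear}(2) applies.
\end{proof}

\section{The orbit of a tuple of periods}\label{s.orbit}

In this section we attach a BC subspace $\Theta_x$ to a tuple of periods $x$. It is the tangent space at $x$ to the tame closure of the orbit of $x$. The goal is Proposition \ref{prop.key}, which says that $\Theta_x^\circ$ accounts for all derivations of $x$ over some smaller field.

\subsection{Automorphisms and fields of definition}
Let $\kappa$ be the cardinality of $C^\flat$. In this section and the next, $F\supseteq C^\flat$ is a spherically complete algebraically closed field with value group $\mathbb R_{>0}$ and residue field of cardinality greater than $2^\kappa$. We write $P=P(F)$ and $\mc K=\mc K(F)$. Every isometric embedding into $F$ of a subfield of cardinality at most $\kappa$ extends to an isometric automorphism of $F$. Indeed, one first extends it to an isomorphism between algebraically closed subfields having the full value group and residue field, and then applies Kaplansky's uniqueness theorem for maximal immediate extensions \cite{Kap}.

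A \emph{constant field} is either $k$ or an algebraically closed perfectoid subfield of $F$ containing $k$. We write $\Aut(F/F')$ for the group of isometric automorphisms over a constant field $F'$, and we put $\Gamma=\Aut(F/k)$. If a bundle on $X_h$ is attached to an isocrystal, then $\Gamma$ acts on its sections by $E$-linear isometries for a Gauss norm, and this action permutes the BC subspaces.

Write a non-zero homogeneous fraction in lowest terms as a scalar times a product of elements $\ell(u_i)^{\pm1}$. Its \emph{field of definition} is the smallest constant field containing the $u_i$. By unique factorization, this does not depend on any choice. For a finite tuple $x$ of homogeneous fractions, $F_x$ is the constant field generated by the fields of definition of the non-zero entries.

\begin{lemma}\label{lem.orbits}\hfill
\begin{enumerate}
\item Let $F'\subseteq C^\flat$ be a constant field. A homogeneous fraction with finite orbit under $\Aut(F/F')$ is defined over $F'$.
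\item Let $x$ be a tuple of homogeneous elements of $P(C^\flat)$ with $F_x\neq k$. Then every neighborhood of $x$ contains more than $2^\kappa$ points of $\Gamma x$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u\in F\setminus F'$ and $|c|<\operatorname{dist}(u,F')$, then $u\mapsto u+c$ defines an isometric $F'$-embedding $F'(u)\to F$, because polynomials over $F'$ split into linear factors. There are more than $2^\kappa$ such $c$. On the other hand, a homogeneous fraction determines each of its $u_i$ up to $2^{\aleph_0}$ choices. This proves (1).

For (2), adjoin to $k$ the elements $u_i$ attached to $x$, one at a time. At the last step where the constant field grows, we obtain a constant field $F'$ and some $u=u_j\notin F'$ such that $F_x$ is the completed separable closure of the completion $K'$ of $F'(u)$. Given $\epsilon>0$, choose $w$ separable over $K'$ such that every $u_i$ is within $\epsilon$ of an element of $K'(w)$. As $c\to0$, the embeddings $K'\to F$ given by $u\mapsto u+c$ tend pointwise to the inclusion. By continuity of roots, they have extensions to $K'(w)$ with the same property, and these are isometric because $K'$ is complete. For every small $c$ we thus obtain $\sigma\in\Gamma$ with $\sigma u=u+c$ and $|\sigma u_i-u_i|\leq\epsilon$ for all $i$. Since $\ell$ is continuous, (2) follows by the same count.
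\end{proof}

\subsubsection{}\label{sss.ideals}
For the rest of this section, fix $x=(x_1,\dots,x_n)$ with $x_i\in P_{d_i}(C^\flat)$. We view it as a point of $V=H^0(\mc V)$, where $\mc V=\bigoplus\mc O(d_i)$ on the curve over $F$. An ideal $I\subseteq\mc K[Z_1,\dots,Z_n]$ is \emph{graded} if it is generated by elements of $P[Z]$ that are homogeneous for the total grading with $\deg Z_i=d_i$. Fix a monomial order. By Buchberger's algorithm, the coefficients of the reduced Gr\"obner basis of a graded ideal are homogeneous fractions. We write $F_I$ for their field of definition. By uniqueness of the reduced basis, $\sigma I$ determines the images of these coefficients under $\sigma\in\Gamma$.

\subsection{The tame closure}
Let $\mc I_x$ be the class of germs at $x$ of tame maps that vanish on $\Gamma x$ near $x$.

\begin{definition}
We put $\Theta_x=\bigcap_{\phi\in\mc I_x}\ker d\phi_x\subseteq V$.
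\end{definition}

By Lemmas \ref{lem.bc}(2) and \ref{lem.tame}(2), we have $\Theta_x=\ker d\phi_x$ for a single $\phi\in\mc I_x$. If $\phi\in\mc I_x$ and $\sigma x$ is near $x$, then $\phi\circ\sigma\in\mc I_x$. It follows that
\begin{equation}\label{eq.equivariance}
d\phi_{\sigma x}(\sigma\Theta_x)=0.
\end{equation}

\begin{lemma}\label{lem.gap}
Let $\mc V'$ be attached to an isocrystal, and let $\alpha_z\colon V'\to M$ be a norm-continuous family of linear maps defined for $z$ near $x$. Suppose that $\alpha_x$ has kernel $K$ and closed image, with closed complement $M''$. If $\alpha_{\sigma x}(\sigma K)=0$ whenever $\sigma x$ is near $x$, then $\alpha_{\sigma x}^{-1}(M'')=\sigma K$ whenever $\sigma x$ is near $x$.
\end{lemma}

\begin{proof}
Write $V'=K\oplus V''$. The space $K_z=\alpha_z^{-1}(M'')$ is the graph of a linear map $K\to V''$ whose norm tends to $0$ as $z\to x$. Since $\|\sigma^{-1}x-x\|=\|\sigma x-x\|$, we have both $\sigma K\subseteq K_{\sigma x}$ and $\sigma^{-1}K\subseteq K_{\sigma^{-1}x}$. By the second inclusion, for $u\in K$,
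\[ \operatorname{dist}(u,\sigma K)=\operatorname{dist}(\sigma^{-1}u,K)\leq\epsilon\|u\|, \]
where $\epsilon\to0$ as $\sigma x\to x$. By the first inclusion, $\sigma K$ projects onto a closed subspace of $K$. For small $\epsilon$, successive approximation shows that this subspace is all of $K$. Hence $\sigma K=K_{\sigma x}$.
\end{proof}

\begin{proposition}\label{prop.manifold}
There is a germ of a submanifold $N\subseteq V$ at $x$, with $T_xN=\Theta_x$, such that:
\begin{enumerate}
\item every element of $\mc I_x$ vanishes on $N$ near $x$;
\item for some $\phi\in\mc I_x$ we have $N=\phi^{-1}(0)$ and $T_zN=\ker d\phi_z$ for all $z\in N$;
\item if $\sigma x$ is near $x$, then $\sigma$ maps the germ of $N$ at $x$ isomorphically onto the germ of $N$ at $\sigma x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $(\phi,M'')$ a \emph{chart} if $\phi\in\mc I_x$, if $\ker d\phi_x=\Theta_x$, and if $M''$ is a closed complement of the image of $d\phi_x$. Then $N=\phi^{-1}(M'')$ is a submanifold near $x$, with $T_zN=d\phi_z^{-1}(M'')$. Fix such an $N$. If $\phi_1\in\mc I_x$ has target $M_1$, then $((\phi,\phi_1),M''\oplus M_1)$ is a chart defining the same $N$. So for (1) it suffices to show that $\phi|_N=0$ for every chart defining $N$.

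If not, choose such a chart for which the order of vanishing $m$ of $\phi|_N$ at $x$ is minimal. Apply \S\ref{ss.elimination} to $\Phi(z,v)=(\phi(z),d\phi_z(v))$, using the complement $M\oplus M''$, where $M$ is the target of $\phi$. Then $u\mapsto\psi(z,u)$ is a linear isomorphism from $\Theta_x$ onto $d\phi_z^{-1}(M'')$. By \eqref{eq.equivariance} and Lemma \ref{lem.gap}, $\widetilde\Phi$ vanishes on $\Gamma x$ near $x$. By Lemma \ref{lem.elimination}, it lies in $\mc I_x$. For $z\in N$, the maps $\psi(z,\cdot)$ trivialize the tangent bundle of $N$, so $\widetilde\Phi|_N$ consists of $\phi|_N$ and all its first derivatives. As $E$ has characteristic zero, it vanishes to order exactly $m-1$. The chart given by $(\phi,\widetilde\Phi)$ contradicts minimality.

This proves (1), and (2) follows. For (3), part (1) applied to $\phi\circ\sigma$ shows that $\sigma$ maps the first germ into the second. It is an isomorphism on tangent spaces by Lemma \ref{lem.gap}.
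\end{proof}

\subsection{The foliation}
Assume from now on that $F_x\neq k$. By Lemma \ref{lem.orbits}(2), $N$ is infinite dimensional, so $\Theta_x^\circ\neq0$. By Lemma \ref{lem.bc}(3), we can choose a sum $\mc G$ of bundles $\mc O(\lambda)$ with $\lambda>0$ and a map $\iota\colon\mc G\to\mc V$ inducing $H^0(\mc G)\cong\Theta_x^\circ$. Let $\mc F\subseteq\mc V$ be the image of $\iota$. It has positive slopes, and we write $r\geq1$ for its rank.

\begin{lemma}\label{lem.family}
After shrinking $N$, there is an analytic map $N\to\Hom(\mc G,\mc V)$, $z\mapsto\iota_z$, with $\iota_x=\iota$, such that each $\iota_z$ has generic rank at most $r$ and induces $H^0(\mc G)\cong(T_zN)^\circ$.
\end{lemma}

\begin{proof}
Let $V'=\Hom(\mc G,\mc V)$ and let $\phi$ be as in Proposition \ref{prop.manifold}(2). For $j\in V'$, put
\[ \Phi_0(z,j)=(\phi(z),\,d\phi_z\circ j),\qquad\Phi(z,j)=(\Phi_0(z,j),\,\wedge^{r+1}j). \]
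Here $d\phi_z\circ j$ is viewed as a continuous linear map on $H^0(\mc G)$, and $\wedge^{r+1}j$ as a map of bundles. Evaluating at each element of $H^0(\mc G)$ and using Lemma \ref{lem.tame}, we see that $\Phi_0$ and $\Phi$ are tame. For $z\in N$ let
\[ K_z=\{j\in V':j(H^0(\mc G))\subseteq T_zN\}. \]
Every $j\in K_z$ maps $H^0(\mc G)$ into $(T_zN)^\circ$. Since $\mc G$ is globally generated, every $j\in K_x$ thus has rank at most $r$. By Proposition \ref{prop.manifold}(3), $K_{\sigma x}=\sigma K_x$ for $\sigma x$ near $x$.

Apply \S\ref{ss.elimination} to $\Phi$ at $(x,0)$. The derivative of $\wedge^{r+1}j$ at $j=0$ is zero, so the kernel is $K_x$, and we choose the complement to contain the targets of $\phi$ and of $\wedge^{r+1}$. Then $\psi(z,u)$ is linear in $u\in K_x$. By Lemma \ref{lem.gap}, $\psi(\sigma x,u)\in\sigma K_x$, so $\widetilde\Phi\in\mc I_x$. Hence $\widetilde\Phi$ vanishes on $N$. For $z\in N$, the map $\iota_z=\psi(z,\iota)$ therefore lies in $K_z$ and has rank at most $r$. At $z=x$, it embeds $H^0(\mc G)$ as a closed subspace of finite codimension in $T_zN$. The same then holds for $z$ near $x$, and Lemma \ref{lem.bc}(3) identifies the image with $(T_zN)^\circ$.
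\end{proof}

The spaces $(T_zN)^\circ$ thus form an analytic subbundle of finite corank in the tangent bundle of $N$. It is trivialized by the vector fields $\xi_e(z)=\iota_z(e)$, for $e\in H^0(\mc G)$.

\begin{lemma}\label{lem.involutive}
For all $e,e'\in H^0(\mc G)$ and $z\in N$, we have $[\xi_e,\xi_{e'}](z)\in(T_zN)^\circ$.
\end{lemma}

\begin{proof}
Fix $z$ and $e$, and let $\dot\iota\colon T_zN\to V'$ be the derivative of the family $\iota_z$. Then
\[ [\xi_e,\xi_{e'}](z)=\dot\iota(\iota_ze)(e')-\dot\iota(\iota_ze')(e). \]
Since $\Phi_0$ is tame, the set $R$ of $(e',j)\in H^0(\mc G)\oplus V'$ such that $(d\Phi_0)_{(z,\iota_z)}$ kills $(\iota_ze',j)$ is a BC subspace. Differentiating $\Phi_0(z,\iota_z)=0$ along $N$ shows that
\[ R=\{(e',j):j-\dot\iota(\iota_ze')\in K_z\}. \]
The linear map $\beta(e',j)=\dot\iota(\iota_ze)(e')-j(e)$ is induced by a map of bundles. On $R$ it agrees with $[\xi_e,\xi_{e'}](z)$ modulo $K_z(e)\subseteq(T_zN)^\circ$. So $\beta(R)\subseteq T_zN$, and hence $\beta(R^\circ)\subseteq(T_zN)^\circ$. Finally, $R^\circ$ maps onto $H^0(\mc G)$, by Lemma \ref{lem.bc}(3).
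\end{proof}

Over a field of characteristic zero, the theorem of Frobenius \cite[9.3.3]{Bou} states that a complemented subbundle of the tangent bundle of an analytic Banach manifold is integrable if it is spanned by vector fields whose brackets lie in it. After shrinking, we may therefore parameterize $N$ by a convergent power series on a product of two balls, the second of them finite dimensional, in such a way that the fibers of the second projection have tangent spaces $(T_zN)^\circ$. We call these fibers the \emph{leaves}. There are at most $2^{\aleph_0}$ of them.

\subsection{Algebraicity of the leaves}

\begin{proposition}\label{prop.key}
Let $x$ be a tuple of homogeneous elements of $P(C^\flat)$ with $F_x\neq k$. There is a constant field $F'\subsetneq F_x$ such that, for every $\mc K(F')$-linear derivation $\delta$ of $\mc K$, the vector $\delta x\in\mc K^n$ lies in the $\mc K$-span of $\Theta_x^\circ$.
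\end{proposition}

\begin{proof}
\emph{Step 1: the field $F'$.} For $z\in N$, let $I_z\subseteq\mc K[Z]$ be the ideal of polynomials vanishing on the leaf through $z$, viewed as a subset of $\mc K^n$. It is graded. A convergent power series on a ball is determined by its germ at any point, so $I_z$ is also the ideal of the germ of that leaf at $z$. The isomorphisms in Proposition \ref{prop.manifold}(3) respect identity components of tangent spaces, and therefore respect germs of leaves. Hence $\sigma I_x=I_{\sigma x}$ whenever $\sigma x$ is near $x$.

Put $I=I_x$ and $F'=F_I$. The ideal $I$ is fixed by $\Aut(F/F_x)$, so $F'\subseteq F_x$ by Lemma \ref{lem.orbits}(1). As $\sigma x$ ranges over a neighborhood of $x$, there are at most $2^{\aleph_0}$ ideals $\sigma I$. Each one determines the field $\sigma F'$, and so determines $\sigma|_{F'}$ up to $2^\kappa$ choices. If $F'=F_x$, this would leave at most $2^\kappa$ points $\sigma x$ near $x$, contrary to Lemma \ref{lem.orbits}(2). So $F'\subsetneq F_x$.

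\emph{Step 2: leading terms.} Let $\Lambda$ be the leaf through $x$, and let $s\in P[Z]$ be homogeneous of total degree $l$. It defines an analytic map $\Lambda\to P_l$. Suppose that this map vanishes to order at least $m\geq1$ at $x$. Its $m$-th derivative is the symmetric multilinear form
\[ s_m(e_1,\dots,e_m)=(\xi_{e_1}\cdots\xi_{e_m}s)(x) \]
on $H^0(\mc G)\cong\Theta_x^\circ$. We claim that $s_m$ is induced by a map of bundles $\Sym^m\mc F\to\mc O(l)$.

The analytic function $z\mapsto ds_z\circ\iota_z$ from $\Lambda$ to $\Hom(\mc G,\mc O(l))$ vanishes to order at least $m-1$ at $x$, because its value on $e$ is $\xi_es$. Let $j\in\Hom(\mc G,\mc O(l))$ be the result of applying $\xi_{e_1}\cdots\xi_{e_{m-1}}$ to it and evaluating at $x$. Then $s_m(e_1,\dots,e_{m-1},e)=j(e)$. Since $\iota_z$ has rank at most $r$, the map
\[ (ds_z\circ\iota_z)\wedge(\wedge^r\iota_z)\colon\ \wedge^{r+1}\mc G\to(\wedge^r\mc V)(l) \]
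is zero for all $z\in\Lambda$. Differentiating $m-1$ times gives $j\wedge(\wedge^r\iota)=0$. As $\iota$ has rank exactly $r$, this means that $j$ factors through $\mc F$. By symmetry, $s_m$ is induced in each variable separately by a map $\mc F\to\mc O(l)$. Choosing a basis of the generic fiber of $\mc F$ inside $\Theta_x^\circ$, we see that $s_m$ extends to a multilinear form on that generic fiber. The extension is regular because $\Theta_x^\circ$ generates $\mc F$. This proves the claim.

\emph{Step 3: the dimension of $R=\mc K[Z]/I$ is at most $r$.} The bundle $\mc P_q=\bigoplus_{i\leq q}\Sym^i\mc V^\vee$ of polynomials of degree at most $q$ in $Z$ has slopes at least $-qd$, where $d=\max d_i$. Filter it by the subbundles $\Fil^m$ of polynomials vanishing on $\Lambda$ to order at least $m$ at $x$, and put $\mc Q_q=\mc P_q/\bigcap_m\Fil^m$. Then $q\mapsto\rk\mc Q_q$ is the affine Hilbert function of $R$, and $\deg\mc Q_q\geq-qd\rk\mc Q_q$. Since $\Fil^m(l)$ is globally generated for large $l$, Step 2 gives injections $\gr^m\mc Q_q\hookrightarrow\Sym^m\mc F^\vee$; for $m=0$ the injection is evaluation at $x$. Lemma \ref{lem.slope} now gives $\rk\mc Q_q=O(q^r)$.

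\emph{Step 4: derivations.} The span $\mc K\Theta_x^\circ\subseteq\mc K^n$ has dimension $r$. After renumbering, it is defined by equations $v_j=\sum_{i\leq r}\lambda_{ji}v_i$ for $j>r$. The order of vanishing on $\Lambda$ at $x$ gives a separated filtration of $R$. By Step 2, leading terms embed its associated graded ring in the ring of polynomial functions on $\mc K\Theta_x^\circ$. The leading terms of $U_i=Z_i-x_i$, $i\leq r$, generate the latter ring. So $R$ embeds in its completion $\mc K[[U_1,\dots,U_r]]$, and there
\[ Z_j=x_j+\sum_{i\leq r}\lambda_{ji}U_i+(\text{higher terms}),\qquad j>r. \]
The ideal $I$ is defined over $\mc K(F')$. By Step 3, each $Z_j\in R$ is therefore algebraic over $\mc K(F')(Z_1,\dots,Z_r)$.

Let $\delta$ be a $\mc K(F')$-linear derivation of $\mc K$. Define a derivation $\widetilde\delta$ of $\mc K[[U]]$ by applying $\delta$ to coefficients and subtracting $\sum_{i\leq r}\delta(x_i)\,\partial/\partial U_i$. It kills $\mc K(F')$ and $Z_1,\dots,Z_r$, so it kills every $Z_j$. The constant term of $\widetilde\delta Z_j=0$ reads $\delta x_j=\sum_i\lambda_{ji}\,\delta x_i$, as required.
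\end{proof}

\section{Vanishing of regular forms}\label{s.vanishing}

In this section we show that the vectors in $\Theta_x$ behave, to any given order at a classical point, like analytic derivations. We then prove Theorem \ref{main.vanishing}.

\subsection{Tangent vectors and analytic relations}\label{ss.relations}
Fix a constant field $F_1\subseteq C^\flat$ other than $k$. Here a \emph{tuple} is a finite set of homogeneous elements of $P(F_1)$, and ``for large $x$'' means for all tuples containing a suitable one. If $a$ is an entry of $x$ and $v\in V$, we write $v(a)$ for the corresponding coordinate of $v$.

Fix a classical point $y\in\mc Y_{C^\flat}$, which we also view as a point of $\mc Y_F$. Let $\mc B\subseteq\mc B_F$ be its completed local rings on the two spaces. We say that $y$ is \emph{defined over $F_1$} if its image $y_1\in\mc Y_{F_1}$ is classical. In this case $t_y\in P_1(F_1)$.

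\begin{lemma}\label{lem.relations}
Let $a$ be a tuple, let $f\in\mc O_{\theta_y(a)}$, and suppose $f(a)\in t_y^{m+1}\mc B$ with $m\geq0$.
\begin{enumerate}
\item If $y$ is not defined over $F_1$, then $f(a)=0$.
\item For large $x$ and all $v\in\Theta_x$, we have $\sum_i\partial_if(a)\,v(a_i)\in t_y^m\mc B_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a connected rational neighborhood $U_1$ of $y_1$, inside a closed annulus of $\mc Y_{F_1}$ that is disjoint from its Frobenius translates, such that $a$ maps $U_1$ into a rational domain on which $f$ is defined. Then $f(a)\in\mc O(U_1)$ vanishes at $y_1$. A non-zero function on $U_1$ vanishes only at classical points, by \S\ref{ss.curve}(4). This proves (1).

Let $U\subseteq\mc Y_F$ be the preimage of $U_1$ and let $R=\mc O(U)$. The inequalities defining $U$ can be written using finitely many Teichm\"uller elements $[u]$ with $u\in\mf m_{F_1}$, and a rational subset does not change under small perturbations of its defining functions. Let $x$ contain $a$, these elements $\ell(u)$, and also $t_y$ if $y$ is defined over $F_1$. Since $\ell$ is a homeomorphism, $\sigma U=U$ whenever $\sigma x$ is near $x$. Such a $\sigma$ acts continuously and $L_0$-linearly on $R$, so $\sigma(f(a))=f(\sigma a)$.

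For $z\in V$ near $x$, put $\tau(z)=z(t_y)^{m+1}$ if $y$ is defined over $F_1$, and $\tau(z)=t_y^{m+1}$ otherwise. In both cases $f(\sigma a)\in\tau(\sigma x)R$ for $\sigma x$ near $x$. Choose a closed $E$-subspace $R'$ complementary to $t_y^{m+1}R$. Then $R=R'\oplus\tau(z)R$ for $z$ near $x$. Let $\phi(z)$ be the $R'$-component of $f(z(a))$ in this decomposition. By Taylor's formula $\phi$ is analytic, and it vanishes on $\Gamma x$ near $x$.

Let $\xi$ be an $A$-point with $\phi(\xi)=0$, and write $f(\xi(a))=\tau(\xi)\rho$. Then $d\phi_\xi$ is identified with
\[ v\longmapsto\sum_i\partial_if(\xi(a))\,v(a_i)-\rho\,d\tau_\xi(v)\ \in\ (R\otimes A)/\tau(\xi). \]
The reduction of $\tau(\xi)$ vanishes at only one point $y'$ of $U$, so the target is a module of finite length over $B^+_{\dR,y'}$. The displayed map is therefore induced by a morphism from $\mc V\otimes A$ to a torsion sheaf on $X_h$. Hence $\phi$ is tame, $\phi\in\mc I_x$, and $d\phi_x$ kills $\Theta_x$. Since $d\tau_x(v)$ is divisible by $t_y^m$, this gives (2).
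\end{proof}

\begin{lemma}\label{lem.approximation}
Let $a$ be a tuple and let $m\geq0$. For large $x$ and every $v\in\Theta_x$, there is a finite $\mc B_F$-linear combination $\delta_v$ of analytic derivations of $\mc B$ such that $v(a_i)\equiv\delta_v(a_i)\pmod{t_y^m\mc B_F}$ for all $i$.
\end{lemma}

\begin{proof}
Choose a maximal family $(b_j)$ of homogeneous elements of $P(F_1)$ with analytically independent values at $y$, and let $D_t,D_j$ be as in Lemma \ref{lem.derivations}. Put
\[ \delta_v=v(t_y)D_t+\sum_{b_j\in x}v(b_j)D_j, \]
where the first term is omitted if $y$ is not defined over $F_1$. We prove by induction on $m$ that, for each homogeneous $c\in P(F_1)$, we have $v(c)\equiv\delta_v(c)\pmod{t_y^m}$ for large $x$ and all $v\in\Theta_x$. This is clear if $m=0$ or if $c$ is one of the $b_j$.

Otherwise, by Lemma \ref{lem.dependence}(2), $\theta_y(c)$ is algebraic over $\mc O_{\theta_y(b)}$ for a finite subfamily $b$. Let $Q$ be its minimal polynomial, viewed as a germ in all the variables, and let $Q'$ be its derivative in the last variable. Then $Q(b,c)\in t_y\mc B$ and $Q'(b,c)$ is a unit.

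If $y$ is not defined over $F_1$, then $Q(b,c)=0$ by Lemma \ref{lem.relations}(1), and we use this relation. If $y$ is defined over $F_1$, then $Q(b,c)\in B^+_{\dR,y_1}$. By \S\ref{ss.curve}(3) there is an $e\in P_m(F_1)$ with
\[ Q(b,c)-t_ye\equiv0\pmod{t_y^{m+1}}, \]
and we use this relation. In either case, the linearization of the relation is satisfied modulo $t_y^m$ by $v$, by Lemma \ref{lem.relations}(2), and by $\delta_v$, by the chain rule. Subtracting, we find
\[ Q'(b,c)\bigl(v(c)-\delta_v(c)\bigr)\equiv t_y\bigl(v(e)-\delta_v(e)\bigr)\pmod{t_y^m}, \]
with the right side absent in the first case. In the second case the right side vanishes modulo $t_y^m$ for large $x$, by induction.
\end{proof}

\begin{proposition}\label{prop.descent}
Let $\omega$ be a regular form whose image in $\Omega_{\mc K(C^\flat)/\mc K(F_1)}$ is zero. Then its image in $\Omega_{\mc K(C^\flat)/\mc K(F_2)}$ is zero for some constant field $F_2\subsetneq F_1$.
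\end{proposition}

\begin{proof}
We can write $\omega=\sum c_i\,da_i$ for a tuple $a$ in $P(F_1)$. The $c_i$ can be chosen to be homogeneous fractions of degree $-\deg a_i$, because $\Omega_{\mc K(C^\flat)/E}$ is obtained by extension of scalars from a graded vector space over the graded field of homogeneous fractions.

Let $x\supseteq a$. Then $v\mapsto\omega(v)=\sum c_i\,v(a_i)$ is a rational map $\mc V\dashrightarrow\mc O$, regular away from the finitely many poles of the $c_i$. Apply Lemma \ref{lem.approximation} at a classical point $y$ above each of these poles, with $m$ at least the order of the poles. For large $x$ and $v\in\Theta_x$, we get $\omega(v)\equiv\omega(\delta_v)\equiv0$ modulo $\mc B_F$, since $\omega$ is regular. So $\omega(v)$ is a regular function on $X_h$.

If $F_x=k$, then the $a_i$ lie in $E$ and $\omega=0$. Otherwise, let $\iota\colon\mc G\to\mc V$ present $\Theta_x^\circ$ as in \S\ref{s.orbit}. As $\mc G$ is globally generated, $\omega\circ\iota$ is a morphism $\mc G\to\mc O$. It is zero because $\mc G$ has positive slopes. Thus $\omega$ kills $\Theta_x^\circ$. Let $F_2\subsetneq F_x\subseteq F_1$ be given by Proposition \ref{prop.key}. Then $\omega(\delta)=0$ for every $\mc K(F_2)$-linear derivation $\delta$ of $\mc K$. Every derivation of $\mc K(C^\flat)$ extends to $\mc K$, so the result follows.
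\end{proof}

\subsection{Proof of Theorem \ref{main.vanishing}}
Even $\mathbb C_p^\flat$ contains infinite descending chains of constant fields \cite{KT}, so Proposition \ref{prop.descent} does not conclude the proof by itself. We measure progress by a transcendence degree.

Let $\omega=\sum_{i=1}^nc_i\,da_i$ be a regular form. Call a constant field $F_1\subseteq C^\flat$ \emph{good} if $\omega$ vanishes in $\Omega_{\mc K(C^\flat)/\mc K(F_1)}$. The field $C^\flat$ is good. Choose a good $F_1$ for which $\trdeg_{\mc K(F_1)}a\leq n$ is maximal.

Let $J\subseteq\mc K[Z]$ be the ideal generated by the polynomial relations of $a$ over $\mc K(F_1)$. It is graded, and $F_J\subseteq F_1$ (see \S\ref{sss.ideals}). The relations of $a$ over $\mc K(F_J)$ generate the same ideal. In characteristic zero, this ideal determines both the transcendence degree of $a$ and the linear relations among the relative differentials $da_i$. We may therefore replace $F_1$ by $F_J$, and assume $F_1=F_J$.

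Suppose $F_1\neq k$. Proposition \ref{prop.descent} gives a good $F_2\subsetneq F_1$, and by maximality $\trdeg_{\mc K(F_2)}a=\trdeg_{\mc K(F_1)}a$. Let $J_2\subseteq J$ be generated by the relations of $a$ over $\mc K(F_2)$. Both ideals are radical and define equidimensional varieties of the same dimension. So $J$ is an intersection of some of the finitely many minimal primes of $J_2$, and it has finite orbit under $\Aut(F/F_2)$. By Lemma \ref{lem.orbits}(1), $F_J\subseteq F_2$, a contradiction. Hence $F_1=k$, which means that $\omega=0$.\qed

\section{Transcendence of periods}\label{s.applications}

In this section we return to the curve $X$ of $C$. We recast Theorem \ref{main.vanishing} as the positivity of a vector bundle and deduce the results of the introduction.

\subsection{The analytic tangent bundle}
Let $x\in H^0(X,\mc E(W))$ and put $r=\dim Y_x$. By the Dieudonn\'e--Manin classification, for some $h$ there is a basis of $W$ in which $\mc E(W)$ pulls back to $\bigoplus\mc O(d_i)$ on $X_h$ and $x$ has homogeneous coordinates $x_i\in P(C^\flat)$. By \S\ref{ss.curve}, $Y_x$ is defined by the polynomial relations among the $x_i$ over $E$. So the rational sections of $\mc T_x^\vee$ on $X_h$ are exactly the differential forms $\sum c_i\,dx_i$.

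For a classical point $y$, put
\[ \mc L_y=\{\delta x:\delta\text{ an analytic derivation of }B^+_{\dR,y}\}\subseteq W\otimes B^+_{\dR,y}. \]
This is a submodule of the completed stalk of $\mc T_x$. Frobenius fixes $x$ and carries analytic derivations to analytic derivations, so $\mc L_y$ depends only on the image of $y$ in $X$.

\begin{theorem}\label{thm.ample}
There is a subsheaf $\mc T_x^{\an}\subseteq\mc T_x$ of finite colength whose completed stalks are the modules $\mc L_y$. All of its slopes are positive.
\end{theorem}

\begin{proof}
Let $\mc T\subseteq\mc T_x$ be any subsheaf of finite colength whose completed stalks contain the $\mc L_y$. A global section of $\mc T^\vee$ gives a regular form on $X_h$, which is zero by Theorem \ref{main.vanishing}. So $\mc T$ has positive slopes, and its colength is at most $\deg\mc T_x$. This bound is uniform in $\mc T$, so the sum of the colengths of the $\mc L_y$ is finite. We may thus take $\mc T$ to have exactly these completed stalks.
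\end{proof}

Let $\mc T_x^{\log}\subseteq\mc T_x^{\an}$ be the subsheaf obtained by using only logarithmic derivations at $\infty$.

\begin{corollary}\label{cor.log}
The bundle $\mc T_x^{\log}$ has non-negative slopes. So does any bundle that receives a generically surjective map from it.
\end{corollary}

\begin{proof}
The logarithmic derivations form the kernel of $\delta\mapsto\theta(\delta t)$. So $\mc T_x^{\log}$ has colength at most one in $\mc T_x^{\an}$. Every non-zero quotient bundle of $\mc T_x^{\an}$ has degree at least $1$, and hence every quotient bundle of $\mc T_x^{\log}$ has degree at least $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.schanuel}]
If $\delta$ is a logarithmic derivation at $\infty$ and $f$ is a local equation of $S$, then $df_x(\delta x)=\delta(f(x))\in t^mB^+_{\dR}$. So $\mc T_x^{\log}\subseteq\mc T_{x,S,m}$, and Corollary \ref{cor.log} gives the statement on slopes. The fiber of $\mc T_x$ at $\infty$ is an $r$-dimensional subspace of $W_C$, so it maps to the normal space of $S$ with rank at least $r-\dim S$. The colength of $\mc T_{x,S,m}$ in $\mc T_x$ is therefore at least $m(r-\dim S)$, and we obtain
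\[ m(r-\dim S)\leq\deg\mc T_x\leq\lambda r. \]
For the last assertion, take $m=1$ and let $S$ be the smooth locus of the Zariski closure of $\theta(x)$ over $L$.
\end{proof}

Theorem \ref{thm.ample} also controls all points of the curve at once. In particular, the values of a given period vector satisfy two or more new relations at only finitely many points.

\begin{corollary}
For each closed point of $X$, choose a classical point $y$ above it, and let $s_y$ be the largest number of analytically independent coordinates of $\theta_y(x)$. If $r>0$, then
\[ \sum_y\max(0,\,r-1-s_y)<\deg\mc T_x. \]
\end{corollary}

\begin{proof}
By Lemma \ref{lem.dependence}, the vectors $\theta_y(\delta x)$, for logarithmic $\delta$, lie in a space of dimension $s_y$. So $\theta_y(\mc L_y)$ has dimension at most $s_y+1$, and the sum is at most $\deg\mc T_x-\deg\mc T_x^{\an}$.
\end{proof}

The next result turns linear independence into algebraic independence.

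\begin{proposition}\label{prop.linear}
Suppose that $Y_x$ spans $W$, that $r\geq1$, and that the slopes of $\mc E(W)$ are at most $\lambda$. Then $\dim W\leq2^{1+(1+2\lambda)r}$.
\end{proposition}

\begin{proof}
Filter $\mc E(W)^\vee$ by the subbundles $\Fil^j$ of linear forms whose restriction to $Y_x$ vanishes to order at least $j$ at $x$. Since $E$ is algebraically closed in $\mc K(C^\flat)$, the variety $Y_x$ is geometrically irreducible. As it spans $W$, the filtration is separated. Leading terms give generically injective rational maps from $\gr^j$ to $\Sym^j(\mc T_x^{\an})^\vee$. Let $s$ be a section of $\Fil^j$ near $y$, and let $\delta_1,\dots,\delta_j$ be analytic derivations at $y$. By the Leibniz rule, the leading term of $s$ takes the value $\langle s,\delta_1\cdots\delta_jx\rangle\in B^+_{\dR,y}$ on $(\delta_1x,\dots,\delta_jx)$. So these maps are regular. The slopes of $\mc T_x^{\an}$ are positive, hence at least $1/r$. Lemma \ref{lem.slope} gives
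\[ \dim W\leq2\binom{r+\lfloor2\lambda r\rfloor}{r}\leq2^{1+(1+2\lambda)r}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary \ref{main.explicit}]
In (1), $x=(f,\varphi f,\dots,\varphi^{h-1}f)$ is a section of the stable bundle $\mc O(1/h)$ on $X$. The element $f$ is transcendental, because it is homogeneous of degree one. So $\mc T_x$ is non-zero, and it has positive degree by Theorem \ref{thm.ample}. By stability, $\mc T_x=\mc O(1/h)$. Thus the $\varphi^jf$, $0\leq j<h$, are algebraically independent, and Theorem \ref{main.schanuel} gives the bound $h-1$. The series are the values for $f=\ell(u^\flat)$, where $u^\flat$ is the chosen system of roots. The bound is attained when $\theta(f)=1$, which occurs by \S\ref{ss.curve}(3).

In (2), let $x=(\varphi^jf_i)$, and replace $W$ by the span of $Y_x$. This is a sub-isocrystal of dimension at least $n$, and $\lambda=1/h\leq1/2$. Proposition \ref{prop.linear} gives $r\geq\frac12\log_2(n/2)$, and Theorem \ref{main.schanuel} gives $\trdeg_L\theta(x)\geq r/2$.

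For the upper bound, let $m=1+\lceil\log_2n\rceil$ and choose $0\neq f\in B^{\varphi^{hm}=p}$. The elements $f,\varphi^hf,\dots,\varphi^{h(m-1)}f$ are algebraically independent, by the first paragraph. Their monomials of degree $m$ span a $\QQ_{p^{hm}}$-vector space of dimension $\binom{2m-1}{m}\geq2^{m-1}\geq n$. The operator $p^{-1}\varphi^h$ acts semilinearly on this space and its $m$-th power is the identity. By Hilbert's Theorem 90, the space has a basis in $B^{\varphi^h=p}$. For $f_i$ in this basis, all the numbers $\theta(\varphi^jf_i)$ lie in the field generated over $\Qb$ by the $hm$ numbers $\theta(\varphi^jf)$, $0\leq j<hm$.
\end{proof}

\subsection{Transversality on moduli of admissible pairs}\label{ss.shimura}
A point $z\in\mc M(C)$ is a modification at $\infty$ from the trivial $G$-bundle to $\mc E_b$. It is given by an element $g\in G(B[1/t])$ with $b\varphi(g)=g$. Choose a Cartan decomposition
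\[ g=k_1\,\nu(t)\,k_2,\qquad k_1,k_2\in G(B^+_{\dR}), \]
where $\nu$ is a cocharacter defined over $\overline{\QQ}_p$. The two lattices induce the filtrations
\[ \pi_{\Hdg}(z)=\theta(k_1)\,o_1,\qquad\pi_{\HT}(z)=\theta(k_2)^{-1}o_2, \]
where $o_1$ and $o_2$ are the two opposite filtrations split by $\nu$.

Let $\mf g=\operatorname{Lie}G$. The bundle $\mc E_{\max}$ is the modification of $\mf g\otimes\mc O_X$ at $\infty$ whose completed stalk consists of the elements
\[ \xi=\Ad(g^{-1})\xi_1+\xi_2,\qquad\xi_1,\xi_2\in\mf g\otimes B^+_{\dR}. \]
The derivative of the period map is the surjection $d\pi\colon\mc E_{\max}\to\infty_*T_{\pi(z)}\mathrm D$ given by
\[ d\pi(\xi)=\bigl(\theta(\xi_1)\cdot\pi_{\Hdg}(z),\ -\theta(\xi_2)\cdot\pi_{\HT}(z)\bigr). \]
It is well defined because an element preserving both lattices preserves both filtrations. We put $\mc E_S=d\pi^{-1}(T_{\pi(z)}S)$. The intersection is \emph{transverse} at $z$ if $H^0(\mc E_{\max})$ maps onto the normal space of $S$. Since $H^1(\mc E_{\max})=0$, this is equivalent to $\mc E_S$ having non-negative slopes. These bundles split as the sum of a trivial bundle, coming from the center of $\mf g$, and a part coming from the derived algebra. In the basic minuscule case, the latter parts are the bundles $\mc E^\circ_{\max}$ and $\mc E_S^\circ$ of \cite[\S6.2]{HK3}. Finally, $\mc T_g\subseteq\mc E_{\max}$ is the subbundle defined by the Frobenius-stable subspace $g^{-1}T_gY_g$.

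\begin{proof}[Proof of Theorem \ref{main.shimura}]
Choose a faithful representation $\rho$ of $G$ and an integer $n$ such that $t^n\rho(g)$ has entries in $B$. Then $x=(t^n\rho(g),t)$ is a period vector. Differentiating the dominant rational map $Y_x\dashrightarrow Y_g$ gives a generically surjective rational map $\mc T_x^{\log}\dashrightarrow\mc T_g\cap\mc E_S$, which sends $\delta x$ to $g^{-1}\delta g$. By Corollary \ref{cor.log}, it suffices to show that this map is regular.

Away from $\infty$ this is clear, since $g\in G(B^+_{\dR,y})$. At $\infty$, for logarithmic $\delta$, we have $g^{-1}\delta g=\Ad(g^{-1})\xi_1+\xi_2$ with
\[ \xi_1=\delta k_1\cdot k_1^{-1},\qquad\xi_2=k_2^{-1}\delta k_2+\Ad(k_2^{-1})\,d\nu(\delta t/t). \]
Both lie in $\mf g\otimes B^+_{\dR}$, and the reduction of the last term stabilizes $\pi_{\HT}(z)$. So $d\pi(g^{-1}\delta g)$ is the tangent vector obtained by applying to the coordinates of $\pi(z)$ the derivation of $C$ induced by $\delta$. This derivation satisfies the chain rule for the local equations of $S$, so the vector is tangent to $S$. This proves the first assertion.

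If $Y_g$ dominates the adjoint group, then $\mc T_g\cap\mc E_S$ maps generically onto the summand of $\mc E_S$ coming from the derived algebra. Hence $\mc E_S$ has non-negative slopes. If $[\mu]$ is minuscule and $d=\dim\Fl_{[\mu]}$, then $\deg\mc E_{\max}=d$ and $\dim\mathrm D=2d$, so $0\leq\deg\mc E_S=\dim_{\pi(z)}S_C-d$.
\end{proof}

\begin{example}\label{ex.special}
Suppose that $b$ is basic, that $[\mu]$ is minuscule, and that $S$ is a point. Then $\mc E_S$ is the intersection of the two adjoint bundles. Its global sections are the elements of $\mf g$ that centralize the motivic Galois group of $z$. By Theorem \ref{main.shimura}, $\mc T_g\cap\mc E_S$ is a subsheaf of $\mf g\otimes\mc O_X$ with non-negative slopes. It therefore equals $\mf h\otimes\mc O_X$ for a space $\mf h$ of such sections. It follows that $Y_g$ is a Frobenius-stable torsor under a connected subgroup $H\subseteq G$ with Lie algebra $\mf h$, and this torsor reduces the admissible pair to $H$. The motivic Galois group is then contained in $H$ and centralized by $H$, so it is commutative. This is how one recovers the characterization of special points in \cite{HK1}: in the basic minuscule case a commutative motivic Galois group is a torus, since its unipotent part would give an extension of trivial objects with trivial Hodge type, and such an extension splits.
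\end{example}

\subsection{An example in height three}

\begin{proof}[Proof of Theorem \ref{main.example}]
Let $C=\mathbb C_p$, let $\mc E(W)=\mc O(1/3)$, and let $D=\End(W)$, a division algebra of dimension $9$ over $\Qp$. For a $3$-dimensional subspace $U\subseteq D$ with basis $d_1,d_2,d_3$, put
\[ \Delta_U(w)=d_1w\wedge d_2w\wedge d_3w. \]
This is a cubic form on $W$, well defined up to $\Qp^\times$. It lies in the $10$-dimensional $\Qp$-vector space of morphisms of isocrystals $\Sym^3W\to\wedge^3W$.

For $0\neq f\in H^0(\mc O(1/3))$, consider the map $\alpha\colon U\otimes\mc O_X\to\mc O(1/3)$ given by $d\mapsto df$. It is injective on global sections. If its image had rank at most $2$, then by stability the image would be a trivial bundle, which cannot have three independent sections. So $\alpha$ is injective, and its cokernel has length one and is supported at the zero of $\Delta_U(f)$. In particular $\Delta_U\neq0$. If $\Delta_U(\theta f)=0$, then by \cite[Theorem D]{SW} the map $\alpha$ is a point of the infinite level Lubin--Tate space. Write $H_U$ for the corresponding formal group. For a fixed $f$, these groups satisfy
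\[ \Hom(H_U,H_{U'})\otimes\QQ=\{d\in D:dU\subseteq U'\}. \]
The Hodge and Hodge--Tate filtrations of $H_U$ are given by the image and kernel of $\alpha$ at $\infty$. They are therefore defined over the field of definition of the point $[\theta f]\in\mathbb P(W)(C)$; note that $\theta f\neq0$, since $\mc O(-2/3)$ has no sections. This point lies on the plane cubic $\Delta_U=0$, so the field has transcendence degree at most one over $\Qb$.

We next find suitable pairs $(U,f)$. Use the coordinates $(f_0,\varphi f_0,\varphi^2f_0)$ on sections, and let $U_0=\QQ_{p^3}$ act diagonally. Then $\Delta_{U_0}$ is a non-zero multiple of the product of the coordinates. Choose $f_0\neq0$ with $\theta(f_0)=0$. The other two coordinates do not vanish at $\infty$. So the derivative of $f\mapsto\Delta_{U_0}(\theta f)$ at this section is a non-zero multiple of the surjection $\theta\colon B^{\varphi^3=p}\to C$. By the implicit function theorem, for every $U$ near $U_0$ there is an $f\neq0$ with $\Delta_U(\theta f)=0$.

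The condition $\{d\in D:dU\subseteq U\}=\Qp$ is Zariski open on the Grassmannian. It is non-empty, since it holds if $U$ contains $1$ and two elements that do not commute. Choose $U$ near $U_0$ that satisfies it and at which the map $U\mapsto[\Delta_U]\in\mathbb P^9(\Qp)$ has locally constant rank, and choose a corresponding $f$. The Grassmannian has dimension $18$, so near $U$ the fiber of this map is a $p$-adic manifold of dimension at least $9$. The same $f$ serves for every $U'$ in this fiber. The orbits of $D^\times$ under left multiplication have dimension at most $8$, so every neighborhood of $U$ in the fiber meets infinitely many orbits. The corresponding groups $H_{U'}$ have the required properties.

Finally, let $z$ be the point of the Lubin--Tate space given by one of these groups. Let $S$ be the smooth locus of the Zariski closure of $\pi(z)$ in $\mathbb P^2\times\mathbb P^2$ over $\Qb$. Since $\dim S\leq1<2$, the component of the intersection through $z$ is exceptional in the sense of \cite[\S6.3]{HK3}. Suppose that $z$ lies on a special subvariety attached to a connected subgroup $H\subseteq\mathrm{GL}_3$. The isocrystal $W$ is simple and the formal group has only scalar endomorphisms, so $H$ acts absolutely irreducibly. Its derived group is thus a form of $\mathrm{SL}_3$ or of $\mathrm{SO}_3$. The normalizer of $\mathrm{SO}_3$ has no cocharacter with weights $(\pm1,0,0)$, so the derived group is $\mathrm{SL}_3$. Hence $z$ lies on no strictly special subvariety.
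\end{proof}

\end{document}
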